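\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dv}{div}

\title[Boundary branching in the Alt-Phillips problem]{The set where the free and fixed boundaries meet in the Alt-Phillips problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the Alt-Phillips problem in $\R^n$ with any exponent $\gamma\in(0,2)$, we study the points where the free boundary meets a flat piece of the fixed boundary carrying zero data. We prove that they form a countably $(n-2)$-rectifiable set, which is discrete in the plane. When $\gamma\in[1,2)$, this set has locally finite $(n-2)$-dimensional measure.

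The key step is a strong unique continuation theorem at the fixed boundary.
\end{abstract}
\maketitle

\section{Introduction}

We ask how often the free boundary in the \textit{Alt-Phillips problem} can reach the boundary of the domain. Let $n\ge2$ and $\gamma\in(0,2)$. Write $x=(x',x_n)$, $B_r^+=B_r\cap\{x_n>0\}$ and $B_r^0=B_r\cap\{x_n=0\}$. A \textit{solution} is a function $u\in C^1(B_1^+\cup B_1^0)$ with
\begin{equation}\label{ap}
\begin{cases}
\Delta u=\gamma u^{\gamma-1}&\text{in }B_1^+\cap\{u>0\},\\
u\ge0&\text{in }B_1^+,\\
u=0&\text{on }B_1^0.
\end{cases}
\end{equation}
Its \textit{free boundary} is $\Gamma(u):=\partial\{u>0\}\cap B_1^+$, and its \textit{boundary branching set} is
$$\mathcal B(u):=\overline{\Gamma(u)}\cap B_1^0.$$
Since $\nabla u=0$ on $\Gamma(u)$, the branching set lies in the \textit{degenerate set}
$$\Sigma(u):=\{x\in B_1^0\cap\overline{\{u>0\}}:\ \nabla u(x)=0\}.$$
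The degenerate set is all of $B_1^0$ for the \textit{half-space solution}
$$U(x_n):=(\sqrt2\,x_n/\beta)^\beta,\qquad \beta:=\frac{2}{2-\gamma}.$$

\medskip

Equation \eqref{ap} comes from the energy $\int|\nabla u|^2/2+u^\gamma\chi_{\{u>0\}}$ of Phillips \cite{P} and Alt-Phillips \cite{AP}. Nonnegative minimizers are solutions, but we never use minimality. The exponent $\gamma=1$ gives the obstacle problem, and the limiting exponent $\gamma=0$ gives the one-phase Bernoulli problem.

Earlier work at the fixed boundary deals mostly with the angle of contact. For $\gamma=1$, the two boundaries are tangent and the free boundary is $C^1$ up to the contact points; see Shahgholian-Uraltseva \cite{SU}, and \cite{IM,I} for fully nonlinear operators. Tangency is due to Chang-Lara and Savin \cite{CS} for $\gamma=0$. It is due to Wang-Yu \cite{WY} for $\gamma\in(1,2)$, also for a class of fully nonlinear operators.

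Tangency puts no restriction on the set of contact points, since a $C^1$ graph can touch a hyperplane along any closed set. Bounding this set is a problem of unique continuation. For $\gamma=0$, Ferreri-Spolaor-Velichkov \cite{FSV} proved that it has Hausdorff dimension at most $n-2$ when the fixed boundary is analytic. In the plane, branching can also be studied by complex analysis \cite{S,DSV,FSV2}. As far as we know, no bound on the size of $\mathcal B(u)$ was available for any $\gamma\in(0,2)$ when $n\ge3$, not even for the obstacle problem.

\medskip

Our main result covers every exponent and every dimension.

\begin{theorem}\label{main}
Let $\gamma\in(0,2)$, and let $u\not\equiv U$ be a solution to \eqref{ap}.

Then $\Sigma(u)$, and hence $\mathcal B(u)$, is countably $(n-2)$-rectifiable: up to an $\cH^{n-2}$-null set, it is covered by countably many $C^1$ manifolds of dimension $n-2$. In particular its Hausdorff dimension is at most $n-2$. If $n=2$, then $\Sigma(u)$ is locally finite in $B_1^0$.
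\end{theorem}

The dimension is optimal. If $u$ vanishes near one point of $B_1^0$ and $\partial_nu>0$ at another, then $\mathcal B(u)$ separates the two points, so $\cH^{n-2}(\mathcal B(u))>0$. This situation occurs, for instance, for minimizers in a long box with large data on one part of the top and zero data elsewhere.

Behind Theorem \ref{main} is the following strong unique continuation property.

\begin{theorem}\label{ucp}
Let $\gamma\in(0,2)$, let $u$ be a solution to \eqref{ap}, and let $x_0\in B_1^0$. If $u-U=O(|x-x_0|^k)$ for every $k$, then $u\equiv U$.
\end{theorem}

For the obstacle problem and for the exponents treated in \cite{WY}, we can say more. Set
$$a:=2\beta-2=\frac{2\gamma}{2-\gamma},$$
and let $\cP_k$ be the space of $k$-homogeneous polynomials that are even in $x_n$ and solve $\dv(x_n^a\nabla P)=0$ in $\{x_n>0\}$.

\begin{theorem}\label{fine}
Let $\gamma\in[1,2)$, and let $u\not\equiv U$ be a solution to \eqref{ap}.

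Then $\Sigma(u)$ has locally finite $\cH^{n-2}$ measure in $B_1^0$. Moreover, it is a disjoint union of sets $\Sigma_k$, $k\ge1$, with the following properties.
\begin{enumerate}
\item $\Sigma_1$ is relatively open in $\Sigma(u)$. It is a $C^1$ manifold of dimension $n-2$ contained in $\mathcal B(u)$.
\item If $x_0\in\Sigma_k$ with $k\ge2$, there is a nonzero $P\in\cP_k$ such that
$$u(x_0+x)=U(x_n)+U'(x_n)P(x)+o(|x|^{\beta+k-1}).$$
\end{enumerate}
\end{theorem}

For $\gamma<1$ we neither assume nor prove tangential contact, and local finiteness of the measure is left open. Our method uses the variational structure of \eqref{ap}, so it does not cover fully nonlinear operators.

\medskip

As in \cite{FSV}, and as in Figalli-Serra \cite{FiS} for interior singular points, we study the deviation from a model solution through an Almgren-type frequency. In \cite{FSV}, a hodograph transform turns this deviation into a function with small gradient. That is not available here. The natural unknown is $\zeta=U^{-1}(u)-x_n$, and $\nabla\zeta$ is unbounded near every boundary point where $\partial_nu>0$. Furthermore, the linearized operator $\dv(x_n^a\nabla\,\cdot\,)$ changes character at $\gamma=2/3$: the fixed boundary has positive capacity for it exactly when $\gamma<2/3$.

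We treat all exponents at once by working with the weight $(U^{-1}(u))^a$, which depends on the solution. With this weight, the boundary layer enters the frequency formula as a nonnegative measure. That measure has a favorable sign where $\zeta>0$. Where $\zeta$ is definitely negative, the free boundary stays away from the fixed boundary, and the interior theory of De Silva-Savin \cite{DS} applies. What remains is a superlinear error. Absorbing such errors into the frequency is an idea from the theory of minimal surfaces \cite{DLS}, also used in \cite{FSV}. We replace the Whitney decompositions of those works by the selection of one good scale. Rectifiability then follows from the scheme of Naber-Valtorta \cite{NV}, which Focardi-Spadaro \cite{FoS} adapted to the thin obstacle problem.

\medskip

Section 2 collects basic estimates and identities. In Section 3 we estimate solutions in terms of their distance to $U$. Section 4 bounds the frequency and proves Theorem \ref{ucp}. Theorems \ref{main} and \ref{fine} are proved in Sections 5 and 6.

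\section{Preliminaries}

We first record pointwise estimates, then integral identities, and finally two results from geometric measure theory. Constants are \textit{universal} if they depend only on $n$ and $\gamma$. Throughout Sections 2 and 3, all constants are universal unless stated otherwise.

\subsection{The transformed solution}
Set
$$w:=\frac{\beta}{\sqrt2}u^{1/\beta},\qquad \zeta:=w-x_n,$$
so that $u=U(w)$. In $\{w>0\}$, equation \eqref{ap} becomes
\begin{equation}\label{eqw}
w\Delta w+\frac a2(|\nabla w|^2-1)=0.
\end{equation}
Two equivalent forms are
\begin{equation}\label{eqz}
\Delta\zeta+\frac{a}{2w}(\nabla w+e_n)\cdot\nabla\zeta=0,\qquad
\dv(w^a\nabla\zeta)=\frac a2w^{a-1}|\nabla\zeta|^2.
\end{equation}
Note that $w^{a/2}\nabla w$, $w^a$ and $w^{\beta-2}$ are constant multiples of $\nabla u$, $u^\gamma$ and $u^{\gamma-1}$. Integrands containing a factor $w^a$ or $w^{a-1}$ are taken to be zero on $\{w=0\}$.

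\begin{lemma}[Gradient estimate]\label{grad}
If $B_r(x)\subset B_1^+$, then
$$|\nabla u(x)|\le C(u(x)^{\gamma/2}+u(x)/r).$$
Equivalently, $|\nabla w(x)|\le C(1+w(x)/r)$ if $w(x)>0$.
\end{lemma}

\begin{proof}
We use Bernstein's method, after scaling to $r=1$. Put $f(t)=\gamma t^{\gamma-1}$. For $\delta>0$, let $\phi(t)=t+(t^\gamma+\delta)^{1/2}$ if $\gamma\le1$, and $\phi(t)=t+(t+\delta)^{\gamma/2}$ if $\gamma>1$. In both cases,
$$\phi'\ge1,\qquad\phi''\le0,\qquad f\le2\phi\phi',\qquad f'\ge2\phi\phi''.$$
Let $v=\int_0^udt/\phi$ and $g=|\nabla v|^2$. Then $g$ is continuous and vanishes on $\{u=0\}$. In $\{u>0\}$ we have $\Delta v=f/\phi-\phi'g$ and
$$\tfrac12\Delta g=|D^2v|^2+(f'-f\phi'/\phi)g-\phi\phi''g^2-\phi'\nabla v\cdot\nabla g.$$
Where $g\ge2$, we have $f'g-\phi\phi''g^2\ge0$ and $|D^2v|^2\ge(\phi')^2(g-2)^2/n$. Hence, where $g\ge C$,
$$\tfrac12\Delta g\ge\tfrac1{2n}(\phi')^2g^2-\phi'\nabla v\cdot\nabla g.$$
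For a cutoff function $\eta$, this gives $\eta^2g\le C$ at the maximum of $\eta^2g$. Now let $\delta\to0$.
\end{proof}

If $w\ge c\rho$ in a ball of radius $2\rho$, Lemma \ref{grad} bounds the drift in the first equation of \eqref{eqz} by $C/\rho$ in the concentric ball of radius $\rho$. The Harnack inequality, the local $L^2$--$L^\infty$ estimate and the $C^{1,\alpha}$ estimate then apply at scale $\rho$. We call these the \textit{interior estimates}.

The next lemma supplies barriers, although \eqref{ap} has no general comparison principle when $\gamma<1$.

\begin{lemma}[Comparison]\label{comp}
Let $D\subset B_1^+$ be open with $\overline D\subset B_1$, and let $\partial^+D$ be the closure of $\partial D\cap\{x_n>0\}$. Let $\phi$ be harmonic near $\overline D$.
\begin{enumerate}
\item If $|\nabla\phi|<1$ in $\overline D$ and $w\le\phi_+$ on $\partial^+D$, then $w\le\phi_+$ in $D$.
\item Suppose that $|\nabla\phi|>1$ in $\overline D$ and $\phi\le0$ on $\partial D\cap\{x_n=0\}$. If $w\ge\phi$ on $\partial^+D$, then $w\ge\phi$ in $D$. If $w>\phi$ on $\partial^+D$, then also $u\ge m\phi$ in $D$ for some $m>0$.
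\end{enumerate}
\end{lemma}

\begin{proof}
For $\delta>0$, let $V^\pm$ be the strictly increasing solutions on $[0,\infty)$ of
$$(V')^2=1\pm(\delta/V)^a,\qquad V^+(0)=0,\quad V^-(0)=\delta,$$
extended by constants to $t<0$. Both tend to $t_+$ locally uniformly as $\delta\to0$. Where $\phi+t>0$, the function $v=V^\pm(\phi+t)$ satisfies
\begin{equation}\label{bar}
v\Delta v+\frac a2(|\nabla v|^2-1)=\frac a2(|\nabla\phi|^2-1).
\end{equation}

(1) Fix $\tau>0$. For small $\delta$, we have $V^-(\phi+t)>w$ on $\partial D$ for all $t\ge\tau$. Decrease $t$ from $+\infty$ to $\tau$. A first contact with $w$ would occur in $D\cap\{w>0\}$. It cannot occur where $\phi+t<0$, since $u$ has no positive local maximum. Nor can it occur where $\phi+t\ge0$, by \eqref{eqw} and \eqref{bar}; if $\phi+t=0$ there, use the even extension of $V^-$. So $w\le V^-(\phi+\tau)$. Let $\delta\to0$ and then $\tau\to0$.

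(2) Fix $\tau>0$. For small $\delta$ and all $t\le-\tau$, we have $V^+(\phi+t)<w$ on $\partial D\cap\{\phi+t\ge0\}$. Increase $t$ from $-\infty$ to $-\tau$, and compare on $\{\phi+t\ge0\}$. A first contact cannot occur at a positive level, by \eqref{bar}. It cannot occur at level zero either, because $(V^+)^\beta(s)\ge\beta\delta^{a/2}s$ while $\nabla u=0$ at interior zeros of $u$. Hence $w\ge\phi-\tau$.

If $w>\phi$ on $\partial^+D$, then for one small $\delta$ the same argument works for all $t<0$. This gives $w\ge V^+(\phi)$, and so $u\ge m\phi$.
\end{proof}

Any test function at a point of $\Gamma(u)$ can be replaced by a harmonic quadratic polynomial with slightly different slope. Thus Lemma \ref{comp} shows that $w$ satisfies $|\nabla w|=1$ on $\Gamma(u)$ in the viscosity sense of \cite{DS}. The improvement of flatness in \cite[Theorem 1.3 and Section 6]{DS}, iterated at each free boundary point and combined with the interior estimates, gives the following.

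\begin{lemma}[De Silva-Savin]\label{flat}
Let $0\le u\in C^1(B_1)$ solve $\Delta u=\gamma u^{\gamma-1}$ in $\{u>0\}$. If $(x_n-\eps)_+\le w\le(x_n+\eps)_+$ in $B_1$ with $\eps\le\eps_0$, then
$$|\nabla w-e_n|\le C\eps\quad\text{in }B_{1/2}\cap\{w>0\}.$$
\end{lemma}

From now on we write $\Sigma=\Sigma(u)$. This set is relatively closed in $B_1^0$.

\begin{lemma}[Growth and nondegeneracy]\label{growth}
If $x_0\in\Sigma$ and $r\le(1-|x_0|)/10$, then
$$cr^\beta\le\sup_{B_r^+(x_0)}u\le Cr^\beta,\qquad\sup_{B_r^+(x_0)}|\nabla u|\le Cr^{\beta-1}.$$
\end{lemma}

\begin{proof}
Rescale to $x_0=0$ and $r=1$. If $w(e_n)$ is large, then $w$ is large on $\overline{B_{1/2}(e_n)}$ by Lemma \ref{grad}. Apply Lemma \ref{comp}(2) in $B_3^+\setminus\overline{B_{1/2}(e_n)}$, with a steep, decreasing, radial harmonic function that vanishes on $\partial B_1(e_n)$. We get $\partial_nu(0)>0$, a contradiction.

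So $w(e_n)\le C$, and Lemma \ref{grad} gives $w\le Cx_n^{-C}$ in $B_8^+$. Thus a small positive power of $u$ has bounded integral. Extended by zero, $u$ is subharmonic. Hence $u\le C$ in $B_6^+$, and $u\le Cx_n$ in $B_4^+$. The gradient bound now follows from Lemma \ref{grad}.

For the lower bound, $v=w^2$ solves $\Delta v=a+(2-a)|\nabla v|^2/(4v)$ in $\{v>0\}$. At a positive interior maximum of $v-c|x-y|^2$ we would have $a\le(2n+|2-a|)c$, which is false for small $c$. So if $v(y)>0$, then $v\ge c\rho^2$ somewhere on $\partial B_\rho(y)$. Let $y\to0$.
\end{proof}

\subsection{Integral identities}
The nonnegative measure
$$d\nu:=\frac a2w^{a-1}|\nabla\zeta|^2dx$$
will play a central role. We also write $e:=w^a(|\nabla w|^2+1)$, a multiple of the energy density.

\begin{lemma}\label{ident}
The function $w^{a-1}$ is integrable on compact subsets of $B_1^+\cup B_1^0$, with a bound that depends on the local Lipschitz norm of $u$. Let $\phi$ be bounded, compactly supported in $B_1$, and locally Lipschitz in $\{w>0\}$, with $\int w^a|\nabla\phi|^2<\infty$. Then
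\begin{equation}\label{outer}
\int w^a\nabla\zeta\cdot\nabla\phi=-\int\phi\,d\nu.
\end{equation}
If $X$ is a Lipschitz vector field with compact support in $B_1$ and $X_n=0$ on $B_1^0$, then
\begin{equation}\label{inner}
\int e\dv X=2\int w^a\nabla w\cdot DX\,\nabla w.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_\tau=\min\{(u/\tau-1)_+,1\}$. Test \eqref{ap} with $\chi_\tau$ times a cutoff function. Locally, this gives
$$\int_{\{u>0\}}u^{\gamma-1}\le C,\qquad\frac1\tau\int_{\{\tau<u<2\tau\}}(|\nabla u|^2+u^\gamma)\le C.$$
The first claim follows because $a-1\ge\beta-2$.

In $\{w>0\}$ we have \eqref{eqz} and $\dv(2w^a\nabla w\otimes\nabla w-e\,\mathrm{Id})=0$. Test these with $\chi_\tau\phi$ and $\chi_\tau X$. The terms containing $\nabla\chi_\tau$ are bounded by $C\tau^{\gamma/2}$ and by $C\sup_{\{u<2\tau\}}|X\cdot\nabla u|$, respectively. Both tend to zero, since $X\cdot\nabla u$ is continuous and vanishes on $\{u=0\}$. Taking first a smooth $\phi\ge0$ shows that $\nu$ is locally finite.
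\end{proof}

For $x\in\Sigma$ and $r\le(1-|x|)/100$, consider the rescalings
$$u_{x,r}=r^{-\beta}u(x+r\,\cdot),\qquad w_{x,r}=r^{-1}w(x+r\,\cdot),\qquad\zeta_{x,r}=r^{-1}\zeta(x+r\,\cdot).$$
All radii below are in this range. By Lemma \ref{growth}, in $B_{10}^+$ the functions $u_{x,r}$ are uniformly Lipschitz and the functions $w_{x,r}$ are uniformly $C^{1/\beta}$.

We now define some functions of $(x,r)$. In these definitions $w$, $\zeta$ and $\nu$ belong to $u_{x,r}$, and integrals are over $B_1^+$. With $y$ as the variable of integration, put
$$\psi=\frac{(1-|y|^2)_+}2,\qquad Z=y\cdot\nabla w-w=y\cdot\nabla\zeta-\zeta,\qquad G=2\int_{y_n}^wt^a(t-y_n)\,dt,$$
and
\begin{gather*}
H=\int G,\qquad\widetilde H=\int w^a\zeta^2,\qquad W=\int\psi w^a|\nabla\zeta|^2-H,\\
I=\int w^aZ^2,\qquad J=\int w^a\zeta Z.
\end{gather*}
These functions are continuous in $(x,r)$ and universally bounded, and $r^{n+a+2}H$ is nondecreasing in $r$. Also
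\begin{equation}\label{Gb}
G\ge cy_n^a\zeta^2,\qquad|G-w^a\zeta^2|\le C|\zeta|^{2+\min\{a,1\}}.
\end{equation}
We often omit the center $x$. A dot denotes $r\,d/dr$.

\begin{lemma}[Weiss formula]\label{weiss}
We have
$$\dot H=2J,\qquad\dot W=2I,\qquad J=W+H-\widetilde H+\int\psi\zeta\,d\nu.$$
\end{lemma}

\begin{proof}
The first identity holds because $\dot w=Z$. The third is \eqref{outer} with $\phi=\psi\zeta$. The second is an averaged form of the formula of Weiss \cite{W}. Indeed, $w^a|\nabla\zeta|^2=e-\frac2{a+1}\partial_nw^{a+1}$, and an integration by parts gives
$$W=\int\psi e-\frac2{a+2}\int w^{a+2}-\text{constant}.$$
Use \eqref{inner} with $X=\psi y$, and then $\dv(w^{a+1}\nabla w)=\frac a2e+w^a|\nabla w|^2$:
\begin{align*}
r\frac{d}{dr}\int\psi e&=\int(|y|^2-(n+a)\psi)e\\
&=2\int w^a(y\cdot\nabla w)^2-\int\psi(ae+2w^a|\nabla w|^2)=2\int w^a(y\cdot\nabla w)Z.
\end{align*}
Subtracting $2\int w^{a+1}Z$ leaves $2I$.
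\end{proof}

Since $\zeta\le w$, we have $\zeta\,d\nu\le\frac a2w^a|\nabla\zeta|^2dy$. Define the \textit{error}
$$\cE:=\int\psi\zeta_-\,d\nu+|H-\widetilde H|.$$
Lemma \ref{weiss} then gives
\begin{equation}\label{Jb}
W-\cE\le J\le(1+a/2)(W+H).
\end{equation}

Let $r_j\to0$, and let $x_j$ stay in a compact subset of $\Sigma$. By Lemmas \ref{grad} and \ref{growth}, a subsequence of $u_{x_j,r_j}$ converges locally uniformly to some $u_0\not\equiv0$, and the gradients converge pointwise and locally boundedly. The limit is $C^1$ in $\{x_n>0\}$ and solves the equation where it is positive. If $W(x_j,Rr_j)-W(x_j,r_j)\to0$ for every $R>1$, then $u_0$ is $\beta$-homogeneous, because $w^aZ^2$ is a multiple of $(y\cdot\nabla u-\beta u)^2$. This is always the case when the center is fixed.

\begin{lemma}\label{cones}
If $n=2$ or $\gamma\ge1$, every $\beta$-homogeneous limit $u_0$ equals $U$.
\end{lemma}

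\begin{proof}
For $\gamma\ge1$, the only nondegenerate homogeneous solution in the half-space is $U$. This is \cite[Lemma 4.4]{WY} for $\gamma>1$, and it is in \cite{SU} for $\gamma=1$.

For $n=2$, write $w_0=|x|g(\theta)$. On each component of $\{g>0\}$, the quantity $g^a((g')^2+g^2-1)$ is constant by \eqref{eqw}. It is not negative, since $g$ vanishes at the endpoints. If it is zero, then $w_0$ is linear in the corresponding sector, so $w_0=x_2$. If it is positive, then $\nabla u_0$ does not tend to zero on the sides of the sector, which must therefore be the whole half-plane. In that case $g''+g<0$, so $w_0$ is concave and not linear. This is impossible, as a nonnegative concave function on a half-plane is independent of $x_1$.
\end{proof}

\subsection{Tools from geometric measure theory}\label{gmt}
Let $d=n-2\ge1$. For a measure $\mu$, define
$$b_\mu(x,t)^2:=\inf_V\,t^{-d-2}\int_{B_t(x)}\operatorname{dist}(y,V)^2d\mu(y),$$
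where $V$ ranges over affine $d$-planes. We use the following two theorems.

\smallskip
\noindent\textit{Discrete Reifenberg theorem} \cite[Theorem 3.4]{NV}. There are dimensional constants $\delta_0>0$ and $D_0\ge1$ with the following property. Let $B_{\rho_i}(x_i)\subset B_2$ be disjoint balls, and let $\mu=\sum\rho_i^d\delta_{x_i}$. If
$$\int_{B_s(x)}\int_0^sb_\mu(y,t)^2\,\frac{dt}t\,d\mu(y)\le\delta_0s^d\quad\text{for all }B_s(x)\subset B_2,$$
then $\mu(B_1)\le D_0$.

\smallskip
\noindent\textit{Rectifiability criterion} \cite{AT}. Let $E$ be compact with $\cH^d(E)<\infty$, and let $\mu=\cH^d|_E$. If $\int_0^1b_\mu(x,t)^2dt/t<\infty$ for $\mu$-a.e. $x$, then $E$ is countably $d$-rectifiable.

\section{Estimates near the half-space solution}

The goal of this section is to show that $\cE$ is superlinear in $H$. We begin with a Harnack inequality in the spirit of \cite{D,CS,DS}. For $z\in\{x_n=0\}$, we use the harmonic polynomial
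$$\Psi_z(x):=|x'-z'|^2-(n-1)x_n^2-x_n.$$
For small $\lambda>0$, on bounded subsets of $\{x_n\ge0\}$,
$$|\nabla(x_n+\lambda\Psi_z)|<1<|\nabla(x_n-\lambda\Psi_z)|.$$

\begin{lemma}[Harnack inequality]\label{harn}
Suppose that $(x_n+m)_+\le w\le(x_n+M)_+$ in $B_1^+$, with $|m|,|M|\le\eps_0$. Then $(x_n+m')_+\le w\le(x_n+M')_+$ in $B_{1/4}^+$, where $p=e_n/2$ and
$$M'=M-c(M-\zeta(p)),\qquad m'=\min\{0,\ m+c(\zeta(p)-m)\}.$$
\end{lemma}

\begin{proof}
Note that $m\le0$. Fix $\delta$ with $(n-1)\delta^2+\delta=1/32$. For $z\in B_{1/4}^0$, let
$$D=\{|x'-z'|<1/4,\ 0<x_n<\delta\}.$$
Then $\Psi_z\ge1/32$ on the lateral side of $D$, $\Psi_z\ge-1/32$ on the top, and $\Psi_z\le0$ on the axis $\{x'=z'\}$.

The interior estimates give $M-\zeta\ge\lambda:=c_1(M-\zeta(p))$ in $B_{3/4}\cap\{x_n\ge\delta\}$. If $\lambda>0$, apply Lemma \ref{comp}(1) in $D$ with
$$\phi=x_n+M+\lambda(\Psi_z-1/32).$$
On the axis we obtain $w\le(x_n+M-\lambda/32)_+$.

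In the same way, $\zeta-m\ge\lambda:=c_1(\zeta(p)-m)$ in $B_{3/4}\cap\{x_n\ge\delta\}$. Let $\lambda'=\min\{\lambda,32|m|\}$. If $\lambda'>0$, apply Lemma \ref{comp}(2) with
$$\phi=x_n+m-\lambda'(\Psi_z-1/32),$$
which is nonpositive on $\{x_n=0\}$. On the axis we obtain $\zeta\ge m+\lambda'/32$. The lemma follows with $c=c_1/32$.
\end{proof}

The truncation in $m'$ reflects the Dirichlet condition. It is inactive above a point where $\zeta<0$, and there we get an oscillation estimate.

\begin{lemma}\label{hold}
Let $z\in\{x_n=0\}$, and suppose that $|\zeta|\le\eps$ in $B_\sigma^+(z)$. Let $y=z+y_ne_n$ satisfy $w(y)>0$ and $\zeta(y)<0$. Then, for a universal $\alpha\in(0,1)$ and for $\max\{y_n,\eps/\eps_0\}\le\rho\le\sigma$,
$$|\zeta-\zeta(y)|\le C\eps(\rho/\sigma)^\alpha\quad\text{in }B_\rho^+(z)\cap\{w>0\}.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{harn} successively in the balls $B_{4^{-i}\sigma}^+(z)$, starting from $M=-m=\eps$ and stopping at a radius comparable to $\rho$. At each step $m'\le\zeta(y)<0$. Hence $M'-m'=(1-c)(M-m)$.
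\end{proof}

In the rest of this section, $w$ and $\zeta$ denote the rescalings at a point of $\Sigma$ and at scale $r$.

\begin{lemma}\label{sup}
For $\sigma\in(0,1)$, we have $\sup_{B_{1-\sigma}^+}|\zeta|\le C\sigma^{-C}H(r)^{1/2}$.
\end{lemma}

\begin{proof}
Let $x\in B_1^+$ with $B_\rho(x)\subset B_1$, and let $M=\sup_{B_\rho^+(x)}|\zeta|$. By the standard iteration lemma, it suffices to prove that
$$|\zeta(x)|\le(1-c)M+C\rho^{-C}H^{1/2}.$$
Let $c_0$ be small. We use \eqref{Gb} in each of the following cases.

Suppose that $M\ge c_0\rho$. We may assume that $|\zeta(x)|\ge M/2$. By H\"older continuity, $|\zeta|\ge c\rho$ in $B_{c\rho^\beta}^+(x)$. So $H\ge c\rho^C$, and the claim follows because $\zeta$ is bounded.

If $M\le c_0\rho$ and $x_n\ge\rho/16$, the interior estimates give $|\zeta(x)|\le C\rho^{-C}H^{1/2}$.

If $M\le c_0\rho$ and $x_n<\rho/16$, the same bound holds at $p=(x',\rho/4)$. Lemma \ref{harn} in $B_{\rho/2}^+((x',0))$ then gives $|\zeta(x)|\le(1-c)M+c|\zeta(p)|$.
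\end{proof}

\begin{proposition}[Error estimate]\label{err}
There are universal constants $K\ge1$ and $\kappa\in(0,1)$ such that, for $\sigma\in(0,1]$,
\begin{equation}\label{erreq}
W(r)+H(r)\le K\sigma^{-K}H(e^\sigma r),\qquad\cE(r)\le K\sigma^{-K}H(e^\sigma r)^{1+\kappa}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eps=\sup_{B_{1+\sigma}^+}|\zeta|$. Use \eqref{outer} with $\phi=\eta^2(\zeta+\eps)\ge0$, where $\eta$ is a cutoff function, and then with $\phi=\psi$. Since $\nu\ge0$, we get
\begin{equation}\label{cacc}
\int_{B_1^+}w^a|\nabla\zeta|^2\le C\eps^2/\sigma^2,\qquad\int\psi\,d\nu\le C\eps/\sigma.
\end{equation}
We claim that
\begin{equation}\label{neg}
\int\psi\zeta_-\,d\nu\le C\sigma^{-2}\eps^{2+\alpha/4}.
\end{equation}
If $\eps^{3/4}\ge c\sigma$, this follows from \eqref{cacc}. Otherwise, $\rho:=\sigma\eps^{1/4}$ satisfies $\eps\le c\rho$. Put $t=C_1\eps^{1+\alpha/4}$ with $C_1$ large. Let $y\in B_1^+$ satisfy $w(y)>0$ and $\zeta(y)\le-t$. We show that
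$$|\nabla\zeta(y)|\le C\eps/\rho.$$

If $y_n\ge\rho/4$, this is an interior estimate. If $y_n<\rho/4$, Lemma \ref{hold} gives $w\le(x_n-t/2)_+$ in $B_\rho^+((y',0))$. So $u$ vanishes near the fixed boundary in this ball, and its extension by zero is a solution in the full ball. The bound then follows from Lemma \ref{flat}.

Splitting the integral at the level $\zeta=-t$, and using Lemma \ref{ident}, we find
$$\int\psi\zeta_-\,d\nu\le t\int\psi\,d\nu+C\frac{\eps^3}{\rho^2}\int_{B_1^+}w^{a-1}\le C\sigma^{-1}\eps^{2+\alpha/4}+C\sigma^{-2}\eps^{5/2}.$$
This proves \eqref{neg}. The term $|H-\widetilde H|$ is bounded by \eqref{Gb}. Finally, apply these estimates with $\sigma/2$ in place of $\sigma$. By Lemma \ref{sup} at scale $e^\sigma r$, we have $\sup_{B^+_{1+\sigma/2}}|\zeta|\le C\sigma^{-C}H(e^\sigma r)^{1/2}$.
\end{proof}

\section{The frequency and unique continuation}

From now on we assume that $u\not\equiv U$. Solutions are analytic where they are positive, so $u$ cannot agree with $U$ on an open set. Hence $H>0$. Likewise $\widetilde H>0$, for otherwise $\{w>0\}$ would be open and closed in a half ball, with $w=x_n$ on it. Define the \textit{frequency} $N$ and the \textit{homogeneity defect} $q$ by
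$$N:=\frac WH,\qquad q:=\frac1H\min_{c\in\R}\int w^a(Z-c\zeta)^2=\frac{I\widetilde H-J^2}{H\widetilde H}.$$
The role of Almgren's frequency is played by $1+N$. By \eqref{Jb},
\begin{equation}\label{Hdot}
\dot H\le C(1+N)H.
\end{equation}

\begin{lemma}\label{Ndot}
At any radius where $\cE\le\frac12\min\{H,W\}$, we have $J\ge W/2$ and
$$\dot N\ge2q-(1+N)\frac{\cE}{H}\frac{\dot H}H.$$
\end{lemma}

\begin{proof}
The first claim follows from \eqref{Jb}. By Lemma \ref{weiss},
$$\dot N=\frac{2(IH-WJ)}{H^2}=2q+\frac{\dot H}{H^2}\Big(J\frac H{\widetilde H}-W\Big).$$
Here $\dot H=2J>0$, and $JH/\widetilde H\ge(W-\cE)(1-\cE/H)\ge W-(1+N)\cE$.
\end{proof}

The error in \eqref{erreq} is measured at a larger radius, so it is useful only where $H$ does not vary too fast. We show that one such scale exists, and that one is enough.

\begin{proposition}[Bounded frequency]\label{bound}
For each $x_0\in\Sigma$ there are $A,r_*>0$ such that $N(x_0,\cdot)\le A$ on $(0,r_*]$. If $\liminf_{r\to0}H(x_0,r)=0$, then $A$ and $r_*$ can be chosen to work at all points of $\Sigma$ near $x_0$.
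\end{proposition}

\begin{proof}
If $\liminf H>0$, then $N$ is bounded because $W$ is. So assume that $\liminf H=0$.

\medskip
\emph{Step 1.} We claim that there is a universal $c_0>0$ with the following property. If $A\ge1$ and
\begin{equation}\label{good}
N\le A\ \text{ on }[r_1,e^{1/A}r_1],\qquad A^KH(r_1)^\kappa\le c_0,
\end{equation}
then $N\le2A$ on $(0,r_1]$.

If not, there are $r_3<r_2\le r_1$ with $N(r_3)=2A$ and $N(r_2)=A$, such that $N\ge A$ on $[r_3,r_2]$ and $N\le2A$ on $[r_3,e^{1/A}r_1]$. Let $r\in[r_3,r_2]$. Since $W$ is monotone,
$$AH(r)\le W(r)\le W(r_1)\le AH(r_1).$$
By \eqref{Hdot}, $H(e^{1/A}r)\le CH(r)$. So \eqref{erreq} with $\sigma=1/A$ gives
$$\cE\le CA^KH^{1+\kappa}\le Cc_0H.$$
As $W\ge H$, Lemma \ref{Ndot} applies, and it yields $\dot N/N\ge-CA^KH^{\kappa-1}\dot H$. Integrating over $[r_3,r_2]$, we get $\log2\le CA^KH(r_2)^\kappa\le Cc_0$. This is false for small $c_0$.

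\medskip
\emph{Step 2.} We find a scale at which \eqref{good} holds. Let $\vartheta=\kappa/(2K^2)$, and choose a small $\rho_0$ with $H(\rho_0)$ small. Define
$$\sigma_j=H(\rho_j)^\vartheta,\qquad\rho_{j+1}=e^{-2\sigma_j}\rho_j.$$
If $H(\rho_{j+1})\le H(\rho_j)/2$ for all $j$, then $\sum\sigma_j<\infty$. The radii then converge to a positive limit at which $H=0$, which is impossible.

So let $j$ be the first index with $H(\rho_{j+1})>H(\rho_j)/2$. Then $H(\rho_j)\le H(\rho_0)$. Since $r^{n+a+2}H$ is monotone, $H$ is comparable to $H(\rho_j)$ on $[\rho_{j+1},\rho_j]$. The first estimate in \eqref{erreq} now gives
$$N<A:=C\sigma_j^{-K}\quad\text{on }[\rho_{j+1},e^{\sigma_j}\rho_{j+1}],$$
where we may take $C\ge1$. We have $1/A\le\sigma_j$ and
$$A^KH(\rho_{j+1})^\kappa\le CH(\rho_j)^{\kappa-K^2\vartheta}\le CH(\rho_0)^{\kappa/2}<c_0.$$
Thus \eqref{good} holds with $r_1=\rho_{j+1}$. The inequalities are strict, so they persist at nearby centers.
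\end{proof}

Suppose that $N\le A$ on $(0,r_*]$. By \eqref{Hdot} and \eqref{erreq}, for $R\ge1$ and $eRr\le r_*$,
\begin{equation}\label{doub}
H(Rr)\le R^CH(r),\qquad\cE(r)\le CH(r)^{1+\kappa}.
\end{equation}
Here and below, constants may also depend on $A$.

\begin{proof}[Proof of Theorem \ref{ucp}]
The hypothesis implies that $x_0\in\Sigma$. Since $|\zeta|\le C|u-U|^{1/\beta}$, it also gives $H(x_0,r)=O(r^k)$ for every $k$. If $u\not\equiv U$, this contradicts \eqref{doub}.
\end{proof}

We do not know that $H$ decays like a power of $r$, so we cannot simply integrate the error in Lemma \ref{Ndot} over all scales. Instead we control it by $W$.

\begin{proposition}[Monotonicity]\label{mono}
Let $x_0\in\Sigma$, and suppose that $N\le A$ on $(0,r_*]$ and $\liminf_{r\to0}H=0$. Then $W(0+)=0$ and $W>0$. With $\theta=\kappa/4$, the function
$$\Phi:=\max\{N,W^\theta\}+CW^\theta$$
satisfies $\dot\Phi\ge q$ for almost every $r\le r_*/e$ with $W(r)\le c$.

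Moreover, at every point of $\Sigma$,
\begin{equation}\label{dini}
\int_0q(x_0,r)\,\frac{dr}r<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Since $-H(r)\le W(r)\le KH(er)$, we have $W(0+)=0$. If $W(r)=0$ for some $r>0$, then $I=J=0$ on $(0,r)$. So $H$ is constant there, hence zero, which is impossible. Thus $W>0$.

Where $N\le W^\theta$, we have $H\ge W^{1-\theta}$, and therefore $q\le I/H\le\frac12W^{\theta-1}\dot W$.

Where $N>W^\theta$, we have $H<W^{1-\theta}$. Then \eqref{doub} gives $\cE/H\le CW^{3\theta}$ and $\cE\le CW^{1+2\theta}$, so Lemma \ref{Ndot} applies. From $J^2\le I\widetilde H\le2IH$ and $J\ge W/2$, we get $\dot H/H\le4\dot W/W$. Hence
$$\dot N\ge2q-CW^{\theta-1}\dot W.$$

In both cases $\dot\Phi\ge q$, provided the constant in $\Phi$ is large. Since $\Phi\ge0$, this proves \eqref{dini} when $\liminf H=0$. When $\liminf H>0$, it follows from $q\le\dot W/(2H)$.
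\end{proof}

\section{Proof of Theorem \ref{main}}

We first linearize the problem at degenerate points. We then show that $q$ controls the flatness of $\Sigma$.

\subsection{Linearized profiles}
Let $r_j\to0$, and let $x_j$ stay in a compact subset of $\Sigma$. Suppose that $N(x_j,\cdot)\le A$ on $(0,r_*]$ and that $\eps_j:=H(x_j,r_j)^{1/2}\to0$. Write $u_j,w_j,\zeta_j$ for the rescalings. By \eqref{doub}, Lemma \ref{sup} and \eqref{cacc}, for each $R\ge1$ and large $j$,
\begin{equation}\label{apriori}
\sup_{B_R^+}\zeta_j^2+\int_{B_R^+}w_j^a|\nabla\zeta_j|^2\le CR^C\eps_j^2.
\end{equation}
By the interior estimates, a subsequence of $\zeta_j/\eps_j$ converges in $C^1_{loc}(\{x_n>0\})$. We call the limit $h$ a \textit{linearized profile}.

The bound \eqref{apriori} shows that thin layers along $\{x_n=0\}$ contribute little to $\int G/\eps_j^2$ and to $\int w_j^a|\nabla\zeta_j|/\eps_j$. So \eqref{eqz}, \eqref{outer} and \eqref{Gb} give
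\begin{equation}\label{lin}
\dv(x_n^a\nabla h)=0,\qquad\int_{B_1^+}x_n^ah^2=1,\qquad\int_{\{x_n>0\}} x_n^a\nabla h\cdot\nabla\phi\le0
\end{equation}
for all nonnegative $\phi\in C_c^1(\R^n)$.

\begin{lemma}\label{sign}
Let $z\in\{x_n=0\}$.
\begin{enumerate}
\item If $\liminf_{x\to z}h(x)<0$, then $u_j\equiv0$ in a fixed half ball centered at $z$, for large $j$.
\item If $h>0$ in a half ball centered at $z$, and $z_j\to z$ in $\{x_n=0\}$, then $\partial_nu_j(z_j)>0$ for large $j$.
\end{enumerate}
In particular, neither hypothesis holds if $z$ is a limit of points of $\Sigma(u_j)$.
\end{lemma}

\begin{proof}
(1) There are $t>0$ and points $y$ arbitrarily close to $z$ with $h(y)<-2t$. Apply Lemma \ref{hold} at such a point, with $\sigma=1$ and $\rho=2|y-z|$ small. We get $w_j\le(x_n-t\eps_j)_+$ in $B_\rho^+((y',0))$, and this ball contains $z$.

(2) Let $h>0$ in $B_{3\rho}^+(z)$. We first claim that $\zeta_j\ge-o(\eps_j)$ in $B_{2\rho}^+(z)$. Otherwise there are $t>0$ and points $y_j$ with $\zeta_j(y_j)\le-2t\eps_j$ and $(y_j)_n\to0$. If $w_j(y_j)=0$, move $y_j$ upward until just after $w_j$ becomes positive. So we may assume that $w_j(y_j)>0$ and $\zeta_j(y_j)\le-t\eps_j$. Lemma \ref{hold} then gives $\zeta_j(y_j',s)\le-t\eps_j/2$ for a small fixed $s>0$. This contradicts $h>0$.

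Now let $D=\{|x'-z_j'|<\rho,\ 0<x_n<\delta\}$, with $\delta<\rho$ so small that $\Psi_{z_j}\ge\rho^2/2$ on the lateral side. Put $\phi=x_n-\lambda\eps_j\Psi_{z_j}$. For small $\lambda$ and large $j$, we have $w_j>\phi$ on the top of $D$ because $h>0$, and on the lateral side by the claim. Lemma \ref{comp}(2) gives $u_j\ge m_j\phi$ with $m_j>0$. Hence $\partial_nu_j(z_j)>0$.
\end{proof}

\begin{lemma}\label{sep}
Let $z$ be a limit of points of $\Sigma(u_j)$. Then neither of the following holds in $B_1^+$:
\begin{enumerate}
\item $h=e^{p\cdot x'}g(x_n)$ with $p\in\R^{n-1}$, and $z=0$;
\item $n=2$, $h=|x|^\lambda g(\theta)$, and $0<|z|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the second case, measure $\theta$ from the ray through $z$. By \eqref{lin}, $g$ is a nonzero bounded solution of
$$g''+\frac at\,g'+|p|^2g=0\qquad\text{or}\qquad g''+a\cot t\;g'+\lambda(\lambda+a)g=0.$$
Both equations have a regular singular point at $t=0$, with exponents $0$ and $1-a$. So either $g(0+)\ne0$, or $a<1$ and $g\sim Bt^{1-a}$ with $B\ne0$. Lemma \ref{sign} excludes $g(0+)\ne0$, and it also excludes $B>0$. If $B<0$, then $x_n^a\partial_nh$ has a negative limit on the boundary near $z$. This contradicts the inequality in \eqref{lin}.
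\end{proof}

The next lemma says that $\zeta$ cannot be nearly invariant, up to a factor, under all tangential translations. Here $\nabla'$ is the gradient in $x'$.

\begin{lemma}\label{nondeg}
For $x\in\Sigma$, let
$$T(x,r):=\frac1H\min_{p\in\R^{n-1}}\int_{B_1^+}w_{x,r}^a|\nabla'\zeta_{x,r}-p\,\zeta_{x,r}|^2.$$
Then $\liminf_{r\to0}T(x,r)>0$.
\end{lemma}

\begin{proof}
Suppose that $T(x,r_j)\to0$, with minimizers $p_j$. We may assume that $H(r_j)$ converges.

If $H(r_j)\to0$, then $\widetilde H/H\to1$, so $p_j$ is bounded by \eqref{apriori}. We obtain a linearized profile with $\nabla'h=ph$ in $B_1^+$. This contradicts Lemma \ref{sep}(1).

If the limit is positive, then $u_{x,r_j}$ tends to a homogeneous $u_0\not\equiv U$ along a subsequence. As at the start of Section 4, $\int_{B_1^+} w_0^a\zeta_0^2>0$, so $p_j$ is again bounded. In the limit, $\nabla'w_0=p\zeta_0$ in $B_1^+\cap\{w_0>0\}$. The two sides have different homogeneities, so both vanish. Hence $u_0$ depends only on $x_n$, and $u_0=U$, a contradiction.
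\end{proof}

\subsection{Completion of the proof}
\emph{The case $n=2$.} Suppose that $x_j\to x_0$ in $\Sigma$ with $x_j\ne x_0$. By Lemma \ref{cones}, $H(x_0,r)\to0$. By \eqref{dini}, there are radii $r_j\in[2|x_j-x_0|,4|x_j-x_0|]$ with $q(x_0,r_j)\to0$. The resulting linearized profile at $x_0$ is homogeneous in $B_1^+$. The points $(x_j-x_0)/r_j$ have a limit point $z$ with $1/4\le|z|\le1/2$. This contradicts Lemma \ref{sep}(2).

\medskip
\emph{The case $n\ge3$.} Let $d=n-2$. For an integer $m$, let $E_m$ be the set of $x\in\Sigma$ with $|x|\le1-1/m$ such that
$$H(x,3r)\le mH(x,r)\quad\text{and}\quad T(x,r)\ge1/m\qquad\text{for all }r\le r_m:=\frac1{300m}.$$
These sets are compact. They cover $\Sigma$, by \eqref{doub} and Lemma \ref{nondeg}.

\medskip
\emph{Step 1.} We claim that for every finite measure $\mu$ on $E_m$, every $x\in E_m$ and every $t\le r_m$,
\begin{equation}\label{jones}
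b_\mu(x,t)^2\le C_mt^{-d}\int_{B_t(x)}q(y,2t)\,d\mu(y).
\end{equation}
Rescale to $x=0$ and $t=1$, and restrict $\mu$ to $B_1$. Let $\bar y$ be the barycenter of $\mu$. Let $v_1,\dots,v_{n-1}$ be an orthonormal eigenbasis, in $\{x_n=0\}$, of the matrix $\int(y-\bar y)\otimes(y-\bar y)\,d\mu$, with eigenvalues $\ell_i$. Then $b_\mu(0,1)^2\le\min\ell_i$, and we may assume that this minimum is positive.

For $y\in E_m\cap B_1$ we have $H(y,2)\le CH(0,3)\le CmH(0,1)$. By the definition of $q$, there is a number $c_y$, continuous in $y$, such that
$$R_y(\xi):=(\xi-y)\cdot\nabla\zeta(\xi)-c_y\zeta(\xi)$$
satisfies
$$\int_{B_1^+}w^aR_y^2\le C_m\,q(y,2)H(0,1).$$
For some constants $p_i$, the choice of $\bar y$ and $v_i$ gives
$$\int\big((y-\bar y)\cdot v_i\big)R_y\,d\mu(y)=-\ell_i(\partial_{v_i}\zeta-p_i\zeta).$$
By the Cauchy-Schwarz inequality, $\ell_i(\partial_{v_i}\zeta-p_i\zeta)^2\le\int R_y^2\,d\mu(y)$. Multiply by $w^a$, integrate over $B_1^+$ and sum over $i$. We obtain
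$$(\min\ell_i)\,T(0,1)\le C_m\int q(y,2)\,d\mu(y),$$
which proves \eqref{jones}.

\medskip
\emph{Step 2.} Let $\delta>0$ be small depending on $m$. By \eqref{dini}, $E_m$ is the union of the compact sets
$$E=\Big\{x\in E_m:\ \int_0^{1/l}q(x,r)\,\frac{dr}r\le\delta\Big\},\qquad l\ge1/r_m.$$
It suffices to show that each of these is rectifiable.

Let $\mu$ be a measure on $E$, and let $s\le1/(2l)$. Suppose that $\mu(B_t(y))\le Dt^d$ for all $y$ and all $\rho\le t\le2s$. Then \eqref{jones} and Fubini's theorem give
\begin{equation}\label{carl}
\int_{B_s(x)}\int_\rho^sb_\mu(y,t)^2\,\frac{dt}t\,d\mu(y)\le C_mD^2\delta\,(2s)^d.
\end{equation}

Fix $\rho>0$. Take a maximal family of disjoint balls $B_\rho(x_i)$ with $x_i\in E$, and let $\mu=\sum\rho^d\delta_{x_i}$. Note that $b_\mu(x_i,t)=0$ for $t\le\rho$. We show by induction on $r=2^j\rho\le1/(8l)$ that $\mu(B_r(x))\le D_0r^d$ for all $x$.

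This is clear for $r=\rho$. Suppose that it holds up to $r$. By covering, $\mu(B_t(y))\le C(n)D_0t^d$ for $\rho\le t\le8r$. If $\delta$ is small, \eqref{carl} verifies the hypothesis of the discrete Reifenberg theorem in $B_{4r}(x)$, for the restriction of $\mu$ to $B_{2r}(x)$. This gives the bound for $2r$.

Letting $\rho\to0$, we conclude that $\cH^d(E\cap B_r(x))\le Cr^d$ for all $x$ and all small $r$. Now apply \eqref{carl} to $\mu=\cH^d|_E$ with $\rho\to0$. The criterion in Section \ref{gmt} shows that $E$ is countably $d$-rectifiable. This proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{fine}}

In this section $\gamma\in[1,2)$, so $a\ge2$. We show that linearized profiles are polynomials, and that the frequency can drop only by integer steps. A covering argument of the kind used for nodal sets in \cite{NV2} then bounds the measure.

Fix a compact set $S\subset\Sigma$. By Lemma \ref{cones}, $H(x,r)\to0$ at each point of $\Sigma$. So $W(x,r)$ decreases to $0$, uniformly on $S$ by Dini's theorem. Applying Lemma \ref{cones} with moving centers, we see that $H\to0$ uniformly on $S$ as well. Set
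$$\lambda(x,r):=1+N(x,r).$$
By Propositions \ref{bound} and \ref{mono}, there is $A$ such that, uniformly for $x\in S$,
\begin{equation}\label{almost}
1\le\lambda(x,s)\le\lambda(x,r)+o(1)\le A\qquad\text{for }s\le r,\text{ as }r\to0.
\end{equation}
In particular $\lambda(x,0+)$ exists. Constants may now depend on $u$ and $S$.

\subsection{Polynomial profiles}
We equip $\cP_k$ with the norm of $L^2(B_1^+,x_n^adx)$. These spaces are mutually orthogonal, by Green's identity. An element of $\cP_k$ is determined by its restriction to $\{x_n=0\}$, since the equation is a recursion for its coefficients in powers of $x_n^2$.

For the rescalings at $(x,r)$, put $\xi=(w^{a+1}-y_n^{a+1})/(a+1)$. Define $\Pi_k(r)\in\cP_k$ by
$$\int_{B_1^+}y_n^a\,\Pi_k(r)P=\int_{B_1^+}\xi P\qquad\text{for all }P\in\cP_k.$$

\begin{lemma}\label{proj}
Let $x\in S$, let $r$ be small, and put $\eps=H(x,r)^{1/2}$. Then
$$\int\psi\,d\nu\le C\eps^{5/4},\qquad\frac{\dot H}H=2N+o(1),\qquad\dot\Pi_k=(k-1)\Pi_k+O(\eps^{5/4}).$$
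\end{lemma}

\begin{proof}
We use the bounds \eqref{apriori}. Let $\delta=\eps^{1/2}$, and let $\chi(y_n)$ be a cutoff function equal to $1$ for $y_n\le\delta$ and to $0$ for $y_n\ge2\delta$. By \eqref{outer} and the Cauchy-Schwarz inequality,
$$\int\psi\chi\,d\nu\le C\delta^{(a-1)/2}\eps\le C\eps^{5/4}.$$
In $\{y_n\ge\delta\}$ we have $w\ge\delta/2$, so this region contributes at most $C\eps^2/\delta$. This proves the first estimate. The second then follows from Lemma \ref{weiss}.

For $P\in\cP_k$, let $M=\int\xi P$. Since $w^a\zeta=\xi+O(\eps^2)$, the identity \eqref{outer} with $\phi=\psi P$ gives
$$\dot M=\int w^aP\,(y\cdot\nabla\zeta-\zeta)=\int\psi w^a\nabla\zeta\cdot\nabla P-M+O(\eps^{5/4}).$$
We have $w^a\nabla\zeta=\nabla\xi-(w^a-y_n^a)e_n$ and $\Delta P=-a\,\partial_nP/y_n$, and $\xi=0$ on $\{y_n=0\}$. Integrating by parts,
$$\int\psi w^a\nabla\zeta\cdot\nabla P=kM+\int\psi\,\frac{\partial_nP}{y_n}\big(a\xi-y_n(w^a-y_n^a)\big).$$
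Here $\partial_nP/y_n$ is a polynomial, and the expression in parentheses is $O(\zeta^2)$. The last estimate follows.
\end{proof}

Let $h$ be a linearized profile with centers $x_j\in S$. The first estimate in Lemma \ref{proj} holds at every scale $Rr_j$. Hence $\int x_n^a\nabla h\cdot\nabla\phi=0$ for all $\phi\in C_c^1(\R^n)$. Tangential difference quotients of $h$ satisfy the same identity, and $h$ has polynomial growth. By Caccioppoli's inequality on large balls, tangential derivatives of high order vanish. So $h$ is a polynomial in $x'$. Solving the ordinary differential equations for its coefficients, which are bounded near $x_n=0$, we find that $h$ is a polynomial even in $x_n$.

By Lemma \ref{sign}, $h$ vanishes at every limit of points of $\Sigma(u_j)$, and in particular at the origin. Thus $h=\sum_{i\ge1}P_i$ with $P_i\in\cP_i$ and $\sum\|P_i\|^2=1$. Since $N=J/H+o(1)$, we can pass to the limit:
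\begin{equation}\label{freqh}
\lambda(x_j,\rho r_j)\to\lambda_h(\rho):=\frac{\sum i\|P_i\|^2\rho^{2i}}{\sum\|P_i\|^2\rho^{2i}},\qquad\frac{\Pi_k(r_j)}{\eps_j}\to P_k.
\end{equation}
In particular, $h$ has degree at most $A$. If $\lambda_h\equiv k$ on an interval, then $h\in\cP_k$.

\begin{lemma}\label{drop}
Let $x,y\in S$, and let $k\ge0$ be an integer.
\begin{enumerate}
\item For each $\eta\in(0,1/2]$ there are $L,\bar r$ with the following property. If $r\le\bar r$ and $\lambda(x,r)\le k+1-\eta$, then $\lambda(x,s)\le k+\eta$ for all $s\le r/L$.
\item There are $c_2,\bar r>0$ such that $|\lambda(x,r)-\lambda(y,r)|\le1/4$ whenever $r\le\bar r$ and $|x-y|\le c_2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k\le A$. If a profile satisfies $\lambda_h(1)\le k+1-\eta$, then $\sum_{i\le k}\|P_i\|^2\ge\eta/(k+1)$. Hence $\lambda_h(1/L)\le k+\eta/2$ for some $L=L(\eta,A)$. Now (1) follows by compactness from \eqref{freqh} and \eqref{almost}.

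For (2), suppose that $r_j\to0$ and $|x_j-y_j|=o(r_j)$. The two sequences of centers produce the same profile. So the two frequencies have the same limit.
\end{proof}

By Lemma \ref{drop}(1), $\lambda(x,0+)$ is an integer. We define
$$\Sigma_k:=\{x\in\Sigma:\ \lambda(x,0+)=k\}.$$
The next lemma handles linear profiles. Its proof uses the barrier from the improvement of monotonicity in \cite[Section 2.3]{WY}.

\begin{lemma}\label{linear}
Suppose that the linearized profile is a positive multiple of $e\cdot x$, where $e$ is a tangential unit vector. Let $\tau\in(0,1)$. For large $j$, all $y,\tilde y\in\Sigma(u_j)\cap B_{1/2}$ satisfy $|(\tilde y-y)\cdot e|\le\tau|\tilde y-y|$.
\end{lemma}

\begin{proof}
Let $e'$ be a tangential unit vector with $e'\cdot e\ge\tau$, and put $v=\partial_{e'}u_j/\eps_j$. We show that $v\ge0$ in $B_{1/2}^+$ for large $j$, uniformly in $e'$.

The function $v$ vanishes on $\{u_j=0\}$. In $\{u_j>0\}$ it solves
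$$\mathcal Lv:=\Delta v-\gamma(\gamma-1)u_j^{\gamma-2}v=0.$$
So $|v|$ is subharmonic. It is locally bounded in $L^2$ by \eqref{apriori}, and hence $|v|\le Cx_n$ in $B_1^+$. Moreover, $v\to U'(x_n)\partial_{e'}h\ge c\tau x_n^{\beta-1}$ locally uniformly in $\{x_n>0\}$. It remains to treat points $z\in B_{1/2}^+\cap\{u_j>0\}$ with $z_n<\delta$, where $\delta$ is small and fixed.

For a large universal $C_1$, we have $\mathcal L(|x-z|^\beta-C_1u_j)\le0$ in $\{u_j>0\}$. Indeed, $\mathcal Lu_j=\gamma(2-\gamma)u_j^{\gamma-1}$, and this settles the case $\gamma=1$. For $\gamma>1$, either $|x-z|^2\ge Cu_j^{2-\gamma}$, in which case $\mathcal L|x-z|^\beta\le0$, or else $|x-z|^{\beta-2}\le Cu_j^{\gamma-1}$.

Consider $v+|x-z|^\beta-C_1u_j$ in $\{u_j>0\}\cap\{x_n<\delta\}\cap B_{1/2}(z)$. It is nonnegative on $\{u_j=0\}$. On $\{x_n=\delta\}$ it is at least $c\tau\delta^{\beta-1}-C\delta^\beta$. On $\partial B_{1/2}(z)$ it is at least $2^{-\beta}-C\delta$. For small $\delta$, the maximum principle gives $v(z)\ge0$.

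Now suppose that $(\tilde y-y)\cdot e>\tau|\tilde y-y|$, and let $z\in\{x_n=0\}$ be near the midpoint of $y$ and $\tilde y$. The monotonicity gives $\partial_nu_j(z)\le\partial_nu_j(\tilde y)=0$. It also gives $z\in\overline{\{u_j>0\}}$, because $y$ lies in this set. So $\Sigma(u_j)$ contains an open subset of $\{x_n=0\}$, contradicting Theorem \ref{main}.
\end{proof}

As long as the frequency stays near one integer, $\Sigma$ avoids a fixed cone. We write $\pi_e$ for the orthogonal projection onto $e^\perp$.

\begin{lemma}\label{cone}
There are $c_3,L,\bar r>0$ and a finite set $\cV$ of tangential unit vectors with the following property. Let $x\in S$, $0\le s\le r\le\bar r$, and let $1\le k\le A+1$ be an integer. Suppose that
$$\lambda(x,r)\le k+\tfrac12,\qquad\lambda(x,\cdot)>k-\tfrac12\ \text{ on }(s,r].$$
Then there is $e\in\cV$ such that
$$|\pi_e(y-x)|\ge c_3|y-x|\qquad\text{for all }y\in\Sigma\text{ with }Ls\le|y-x|\le r/L.$$
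\end{lemma}

\begin{proof}
Choose a $\frac14$-dense finite set $\cV$ and $\eta'>0$ such that $\max_{\cV}|P|\ge4\eta'$ for every $P\in\cP_k$ with $\|P\|=1$ and $k\le A+1$. Let $\eta$ be small, and apply Lemma \ref{drop}(1) to $k$ and to $k-1$. For large $L$ and small $\bar r$, we get
\begin{equation}\label{pinch}
|\lambda(x,\rho)-k|\le\eta\qquad\text{for }Ls/2\le\rho\le2r/L,\ \rho>0.
\end{equation}
We may assume that $Ls\le r/L$. As $\eta$ and $\bar r$ tend to zero, the profiles obtained at the scales $\rho\in[Ls,2r/L]$ belong to $\cP_k$.

If $k=1$, use Lemma \ref{linear} with $\tau=1/2$ at scale $2r/L$. By compactness, the conclusion holds with $c_3=1/2$ for a nearby vector in $\cV$.

Let $k\ge2$, and put $\widehat\Pi=\Pi_k/\|\Pi_k\|$. By compactness, for $\rho\in[Ls,r/L]$ and $y\in\Sigma\cap\partial B_\rho(x)$,
$$\|\Pi_k(\rho)\|\ge\tfrac12H(\rho)^{1/2},\qquad\Big|\widehat\Pi(\rho)\Big(\frac{y-x}\rho\Big)\Big|\le\eta'.$$
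On this range, Lemma \ref{proj} gives $\dot H\ge H$ and $\|\rho\frac d{d\rho}\widehat\Pi\|\le CH^{1/8}$. So the total variation of $\widehat\Pi$ is at most $CH(r/L)^{1/8}$, which is small. Hence the single polynomial $P=\widehat\Pi(r/L)$ satisfies $|P((y-x)/|y-x|)|\le2\eta'$ for all the points $y$ in the statement. Choose $e\in\cV$ with $|P(\pm e)|\ge4\eta'$. The conclusion follows from the Lipschitz bound on $P$.
\end{proof}

\subsection{Completion of the proof}
\emph{Finite measure.} By Theorem \ref{main}, we may assume that $d=n-2\ge1$. Fix $L$ and $\bar r$ for which Lemma \ref{cone} holds, and for which Lemma \ref{drop} holds with $\eta=1/4$. We prove the following claim by induction on $k\le A+1$.

\smallskip
\noindent\textit{If $E\subset S$ has diameter at most $r\le\bar r$, and $\lambda(\cdot,r)\le k+\frac12$ on $E$, then $\cH^d(E)\le M_kr^d$.}
\smallskip

For $k=0$ the set $E$ is empty. Let $k\ge1$. For $x\in E$, define
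$$s_x=\sup\{s\le r:\ \lambda(x,s)\le k-\tfrac12\},$$
with $s_x=0$ if there is no such $s$. Split $E$ into a bounded number of pieces, each of diameter at most $r/L$, on which Lemma \ref{cone} provides a common direction $e$. It is enough to treat one piece, still called $E$. For $x,y\in E$,
\begin{equation}\label{graph}
|x-y|\ge L\min\{s_x,s_y\}\quad\Longrightarrow\quad|\pi_e(x-y)|\ge c_3|x-y|.
\end{equation}
In particular, the points with $s_x=0$ form a set of measure at most $Cr^d$.

Cover the other points by balls $B_{c_2s_i}(x_i)$, where $s_i=s_{x_i}>0$, such that the balls $B_{c_2s_i/5}(x_i)$ are disjoint. If $y\in E\cap B_{c_2s_i}(x_i)$, then Lemma \ref{drop} gives first $\lambda(y,s_i)\le k-\frac14$, and then $\lambda(y,s_i/L)\le k-\frac12$. The induction hypothesis, applied to a bounded number of pieces, yields
$$\cH^d(E\cap B_{c_2s_i}(x_i))\le CM_{k-1}s_i^d.$$

It remains to bound $\sum s_i^d$. Call $i\ne j$ \textit{neighbors} if $|x_i-x_j|<L\min\{s_i,s_j\}$. By disjointness, neighbors have comparable radii, and each index has a bounded number of neighbors. So the indices split into a bounded number of classes, none of which contains a pair of neighbors. Within one class, \eqref{graph} gives
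$$|\pi_e(x_i-x_j)|\ge c_2c_3(s_i+s_j)/5.$$
Thus the $d$-dimensional balls of radii $c_2c_3s_i/5$ about the points $\pi_e(x_i)$ are disjoint. They lie in a ball of radius $Cr$, so $\sum s_i^d\le Cr^d$. This proves the claim. Taking $k\ge A$ gives $\cH^d(S)<\infty$.

\medskip
\emph{The set $\Sigma_1$.} By Lemma \ref{drop}, $\Sigma_1$ is relatively open in $\Sigma$. Let $x_0\in\Sigma_1$. Along a sequence $r_j\to0$, the profile at $x_0$ is a positive multiple of some $e\cdot x$.

By Lemma \ref{sign}, for large $j$, the function $u_j$ vanishes near $-e/4$, and $\partial_nu_j>0$ on the fixed boundary near $e/4$. So every segment parallel to $e$ that joins these two neighborhoods within $\{x_n=0\}$ meets $\Sigma(u_j)$. By Lemma \ref{linear}, it does so exactly once, and $\Sigma$ is a Lipschitz graph near $x_0$. The solution vanishes near the boundary points on one side of the graph. Hence every point of the graph lies in $\mathcal B(u)$.

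The number $\tau$ in Lemma \ref{linear} is arbitrary. So near each of its points, the graph has arbitrarily small Lipschitz constant in suitable coordinates. It is therefore $C^1$.

\medskip
\emph{The sets $\Sigma_k$ with $k\ge2$.} Let $x_0\in\Sigma_k$. Every profile at $x_0$ belongs to $\cP_k$, so $\|\Pi_k\|/H^{1/2}\to1$. Also $\dot H\ge H$ for small $r$, so $H^{1/8}$ is integrable against $dr/r$. By Lemma \ref{proj}, both $\log\|r^{1-k}\Pi_k\|$ and $\widehat\Pi$ converge as $r\to0$. Thus $r^{1-k}\Pi_k\to P$ for some nonzero $P\in\cP_k$.

By \eqref{freqh}, the functions $r^{1-k}\zeta_{x_0,r}$ converge to $P$ locally uniformly in $\{x_n>0\}$, and they are bounded in $B_1^+$. Since $\beta\ge2$,
$$u_{x_0,r}=U(x_n)+U'(x_n)\zeta_{x_0,r}+O(\zeta_{x_0,r}^2).$$
As $U'(0)=0$, it follows that $r^{1-k}(u_{x_0,r}-U)\to U'(x_n)P$ uniformly in $B_1^+$. This is the stated expansion, and Theorem \ref{fine} is proved. \qed

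\end{document}
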